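# Birch's theorem with restricted digits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F_1,\dots,F_R$ be integer forms of degree $d\ge 2$. We prove the Hardy–Littlewood asymptotic formula for the system $\mathbf F(x)=\mathbf m$ when the base $b$ digits of all the variables are confined to a fixed set, such as $\{0,1\}$, provided that the system has rank at least $21Rd^32^d\log b$. The dependence on $b$ and $R$ is best possible. We deduce a Hasse principle with restricted digits for a nonsingular form in sufficiently many variables.

## 1. Introduction

A classical theorem of Birch [4] counts the integer solutions, in a large box, to a system of $R$ equations given by forms of degree $d$. It applies once a certain singular locus has codimension greater than $R(R+1)(d-1)2^{d-1}$, and it yields the Hasse principle for such systems. See [9, 17] for some later improvements.

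Versions of the theorem are known in which the variables are primes [6] or friable numbers [19]. For integers with restricted digits, which can be far sparser, the earlier work known to me concerns diagonal equations. In this paper we treat general forms.

Fix a base $b\ge3$ and a set $D\subseteq\{0,\dots,b-1\}$ whose differences have greatest common divisor $1$. Write
$$\mathcal S_n:=\Big\{\sum_{0\le j<n}u_jb^j: u_j\in D\Big\},\qquad N:=b^n.$$
Let $\mathbf F=(F_1,\dots,F_R)$ be integer forms of degree $d\ge2$ in $s$ variables. The *rank* $\operatorname{rk}\mathbf F$ is the least codimension of $\{x\in\mathbb C^s:\nabla(\xi\cdot\mathbf F)(x)=0\}$ as $\xi$ ranges over $\mathbb R^R\setminus\{0\}$. A single nonsingular form has rank $s$.

The local densities are defined using Cantor measures. Let $u_0,u_1,\dots$ be independent and uniform in $D^s$. Let $\lambda_\infty$ be the law of $\sum u_jb^{-j-1}$ in $\mathbb R^s$, and let $\lambda_b$ be the law of $\sum u_jb^j$ in $\mathbb Z_b^s$, where $\mathbb Z_b=\prod_{p\mid b}\mathbb Z_p$. For primes $p\nmid b$, let $\lambda_p$ be Haar measure on $\mathbb Z_p^s$. Write $\sigma_\infty$ for the density of $\mathbf F_*\lambda_\infty$, and for $v=b$ or $v=p\nmid b$ put
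$$\sigma_v(\mathbf m):=\lim_{j\to\infty}v^{jR}\lambda_v\{x:\mathbf F(x)\equiv\mathbf m \ (\mathrm{mod}\ v^j)\}.$$

**Theorem 1.1.** *Suppose that $\operatorname{rk}\mathbf F\ge 21Rd^32^d\log b$. Then $\sigma_\infty$ exists and is continuous, the limits $\sigma_v$ exist, and their product converges absolutely. For some $c>0$ we have, uniformly in $\mathbf m\in\mathbb Z^R$,*
$$\#\{x\in\mathcal S_n^s:\mathbf F(x)=\mathbf m\}=\frac{|D|^{ns}}{N^{dR}}\Big(\sigma_\infty(\mathbf m/N^d)\,\sigma_b(\mathbf m)\prod_{p\nmid b}\sigma_p(\mathbf m)+O(e^{-c\sqrt n})\Big).$$

With more variables, we can say exactly when the main term is positive.

**Theorem 1.2.** *There is $s_0=s_0(b,d)$ with the following property. Let $F$ be a nonsingular integer form of degree $d$ in $s\ge s_0$ variables. The number of zeros of $F$ in $\mathcal S_n^s$ is asymptotic to a positive multiple of $|D|^{ns}N^{-d}$ if and only if all of the following hold.*

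1. *$F$ has a zero $x\in\operatorname{supp}\lambda_\infty$ such that, for more than half of the indices $i$, $x_i$ is irrational and $\partial_iF(x)\ne0$.*
2. *$F$ has a zero $x\in\operatorname{supp}\lambda_b$ such that, for more than half of the indices $i$, $\partial_iF(x)$ is nonzero in every $\mathbb Z_p$ with $p\mid b$.*
3. *$F$ has a nontrivial zero over $\mathbb Q_p$ for every $p\nmid b$.*

*Remarks.* If $D=\{0,1\}$ and $s<dR\log_2b$, then $|D|^{ns}N^{-dR}\to0$, although $x=0$ always solves $\mathbf F(x)=0$. So the factor $R\log b$ in Theorem 1.1 cannot be improved. The dependence on $d$ is within a factor $O(d^2)$ of Birch's. The number $s_0$ in Theorem 1.2 is much larger, and I have not computed it. When $0\in D$ the condition on differences costs nothing, since one can divide the digits by their common factor.

The closest earlier result is due to Green [12], who solved Waring's problem with two permitted digits. He obtains a mean value estimate of the correct order for $d$th powers using $16b^{9d^2}$ variables. Our estimate (2.1) gives this with $O(d^32^d\log b)$ variables. Before that, Biggs [2] and Biggs and Brandes [3] studied diagonal equations over additively sparse digit sets in a prime base.

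*Notation.* We put $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\mathbb Z$. Vectors and matrices carry the sup norm $|\cdot|$, and logarithms are natural. Let $\phi(z):=\mathbb E_{u\in D}\,e(uz)$. Let $\Gamma=(\Gamma_1,\dots,\Gamma_R)$ be the symmetric $d$-linear forms with $\Gamma(x,\dots,x)=d!\,\mathbf F(x)$; they have integer coefficients. Unless otherwise stated, implied constants may depend on $b$, $\mathbf F$ and any forms or parameters fixed in the argument at hand. They never depend on $n$, $\mathbf m$, $\theta$, $\delta$ or $\ell$.

## 2. An outline of the proof

We use the circle method. The relevant exponential sum is $S(\theta):=\mathbb E_{x\in\mathcal S_n^s}e(\theta\cdot\mathbf F(x))$. It is bounded by
$$\Psi(\theta):=\sup_P\big|\mathbb E_{x\in\mathcal S_n^s}\,e(\theta\cdot\mathbf F(x)+P(x))\big|,$$
where $P$ ranges over real polynomials of degree less than $d$. We prove two statements about the large values of $\Psi$. In both, $\mathbf F$ is as in Theorem 1.1 and $0<\delta\le1$.

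**Proposition 2.1.** *There is $K=K(b,d,R)\ge1$ such that the following holds for some $Q\ll\delta^{-K}$. If $\Psi(\theta)\ge\delta$, then $|\theta-\mathbf a/q|\le QN^{-d}$ for some $\mathbf a\in\mathbb Z^R$ and some positive integer $q\le Q$.*

**Proposition 2.2.** *The set of $\theta\in[0,1]^R$ with $\Psi(\theta)\ge\delta$ has measure $O(\delta^{-0.96}N^{-dR})$. In particular,*
$$\int_{[0,1]^R}\Psi(\theta)\,d\theta\ll N^{-dR}.\tag{2.1}$$

Theorem 1.1 is deduced from these in Section 3. The first is a version for forms of Green's log-free Weyl estimate [12, Proposition 2.1]. The second is the main work.

To see the difficulty informally, take $D=\{0,1\}$, $F=x_1x_2+x_3x_4+\cdots$ and $\theta=1/N$. Changing one digit moves the phase by only $O(1/b)$ modulo $1$, so one expects $|S(\theta)|$ to be about $\exp(-Cns/b^2)$. A pointwise minor arc bound would therefore need $s\gg b^2$. We show instead that such frequencies are rare, in three steps.

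*Decoupling and repulsion.* Separating $d$ blocks of $\ell$ digits replaces $\mathbf F$ by $\Gamma$. A positivity argument then bounds $\Psi(\theta)\Psi(\theta')$ by a multilinear sum depending only on $\theta-\theta'$. Thus we need only study real multilinear forms $\xi\cdot\Gamma$, where $\xi$ is a rescaling of $\theta-\theta'$. This is a digital version of Rydin Myerson's repulsion principle [17], which builds on work of Bentkus and Götze [1] and Müller [16].

*Bilinear forms.* Suppose that a matrix is not extremely well approximated by sums of a rational matrix and a matrix of rank less than $k$. We show that its bilinear sum is $O(e^{-k\ell/10})$. This rate does not depend on $b$, which is the source of the bound $\log b$. The deep input is a theorem of Corso and Shmerkin [7], extending work of Hochman [13] and Shmerkin [18] on self-similar measures.

*From bilinear to multilinear.* An induction gives the same rate for $\xi\cdot\Gamma$ outside a set of $\xi$ of Hausdorff dimension zero. It follows that the set where $\Psi$ is large hardly branches, except at the first and last $O(\ell)$ digits of $\theta$.

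Theorem 1.2 is proved in Section 9.

## 3. Reduction to the large value estimates

*Proof of Theorem 1.1, assuming Propositions 2.1 and 2.2.* Let $\mathfrak M(Q)\subseteq(\mathbb R/\mathbb Z)^R$ be the union of the boxes $|\theta-\mathbf a/q|\le QN^{-d}$ with $q\le Q$. Fractions $\mathbf a/q$ are taken modulo $1$ and in lowest terms. Off $\mathfrak M(Q)$, Proposition 2.1 gives $\Psi\ll Q^{-1/K}$. Integrating Proposition 2.2 over $\delta\ll Q^{-1/K}$, we get
$$\int_{\theta\notin\mathfrak M(Q)}|S(\theta)|\,d\theta\ll Q^{-\eta}N^{-dR},\qquad \eta:=\frac1{25K}.\tag{3.1}$$

Put $I(\beta):=\int e(\beta\cdot\mathbf F)\,d\lambda_\infty$, and let $G(\mathbf a/q)$ be the mean of $e(\mathbf a\cdot\mathbf F/q)$ with respect to $\lambda_b\times\prod_{p\nmid b}\lambda_p$. We claim that for large $n$ and $q\le2^{n/4}$,
$$S(\mathbf a/q+\beta N^{-d})=G(\mathbf a/q)I(\beta)+O\big(qe^{-c_0n/\log 2q}+|\beta|N^{-1/4}\big).\tag{3.2}$$

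Write $q=q_1q_2$, where $q_1$ divides a power of $b$ and $(q_2,b)=1$. The top $\lfloor n/3\rfloor$ digits determine $x/N$ to within $O(N^{-1/3})$, and the bottom $\lfloor n/3\rfloor$ determine $x$ modulo $q_1$. It suffices to show that the middle digits make each coordinate uniform modulo $q_2$, with an acceptable error in total variation.

If $q_2\nmid h$, then $\|hb^j/q_2\|\ge1/q_2$ for all $j$. Hence $\|hb^j/q_2\|\ge1/2b$ at least once in every $O(\log2q)$ consecutive values of $j$. By the hypothesis on $D$, $|\phi(z)|$ is bounded away from $1$ when $\|z\|\ge1/2b$. So every nontrivial Fourier coefficient modulo $q_2$ is $O(e^{-c_0n/\log2q})$, and (3.2) follows.

Next fix $Q<Q'$, restrict the integral in (3.1) to $\mathfrak M(Q')$, and let $n\to\infty$ using (3.2). Letting $Q'\to\infty$ afterwards gives
$$\sum_{\mathbf a/q}\int_{\max(q,|\beta|)>Q}|G(\mathbf a/q)I(\beta)|\,d\beta\ll Q^{-\eta}.$$
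Since $G(0)=1$ and $|I|\ge1/2$ near the origin, it follows that
$$\int_{|\beta|>Q}|I(\beta)|\,d\beta+\sum_{\mathbf a/q:\ q>Q}|G(\mathbf a/q)|\ll Q^{-\eta}.\tag{3.3}$$

In particular $I$ is integrable, so $\sigma_\infty(t)=\int I(\beta)e(-\beta\cdot t)\,d\beta$ is a continuous density for $\mathbf F_*\lambda_\infty$. Also, for each positive integer $M$,
$$\sum_{\mathbf a/q:\ q\mid M}G(\mathbf a/q)e(-\mathbf a\cdot\mathbf m/q)=M^R\,\mathbb P\big(\mathbf F\equiv\mathbf m\ (\mathrm{mod}\ M)\big).\tag{3.4}$$
By (3.3) and independence, the $\sigma_v(\mathbf m)$ exist and their product converges absolutely to the sum over all $\mathbf a/q$.

Finally, the number of solutions is $|D|^{ns}\int S(\theta)e(-\theta\cdot\mathbf m)\,d\theta$. Take $Q=e^{c_1\sqrt n}$ with $c_1$ small. For large $n$ the boxes of $\mathfrak M(Q)$ are disjoint, with total measure $O(Q^{2R+1}N^{-dR})$. Apply (3.1) outside them and (3.2) inside them, and complete the sum and integral using (3.3). ∎

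## 4. Decoupling and repulsion

We compare every digit set with one model. Let $\mu_\ell$ be the law of $\sum_{i=1}^\ell b^{-i}\epsilon_i$, where all entries of the vectors $\epsilon_i\in\{0,1\}^s$ are independent and equal to $1$ with probability $1/10$. Let $\nu_\ell$ be the law of $y-y'$, with $y,y'\sim\mu_\ell$ independent. Then
$$\widehat{\nu_\ell}(b^\ell z)=W_\ell(z):=\prod_{i=1}^s\prod_{0\le j<\ell}w(b^jz_i),\qquad w(t):=1-0.36\sin^2\pi t.$$
We also write $W_\ell$ for the corresponding function of one variable. For a real $r$-linear form $T$ on $\mathbb R^s$, define
$$\Lambda_\ell(T):=\mathbb E\,e\big(b^\ell T(h_1,\dots,h_r)\big)\in[0,1],$$
where $h_1,\dots,h_r\sim\nu_\ell$ are independent.

The next observation lets us pass to lazier random variables, a familiar device in Littlewood–Offord theory (see, for example, [14]).

**Lemma 4.1.** *Let $T$ be a real multilinear form and let $h_1,\dots,h_r$ be independent symmetric random vectors. Then $\mathbb E\,e(T(h_1,\dots,h_r))$ does not decrease if the law of one $h_i$ is replaced by a symmetric law whose Fourier transform is everywhere at least as large.*

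*Proof.* Conditional on the other vectors, the expectation is a value of that Fourier transform. ∎

In particular, deleting digits from the $h_i$ cannot decrease the expectation defining $\Lambda_\ell(T)$.

For $d\ell\le n$, put $a_-:=\binom d2\ell$ and $a_+:=dn-\binom{d+1}2\ell$. Thus $a_+-a_-=dn-d^2\ell$.

**Proposition 4.2.** *Suppose that $d\ell\le n$ and that $a\in[a_-,a_+]$ is an integer. Then for all $\theta,\theta'\in\mathbb R^R$,*
$$\big(\Psi(\theta)\Psi(\theta')\big)^{2^d}\le\max_{1\le g\le b^d}\Lambda_\ell\big(gb^{a+(d-1)\ell}(\theta-\theta')\cdot\Gamma\big),$$
*the maximum being over integers $g$.*

*Proof.* We first decouple the digits, as in [12, Section 5] and [8], using consecutive blocks. There are disjoint intervals $[a_i,a_i+\ell)\subseteq[0,n)$ with $a_1+\dots+a_d=a$: start with the intervals packed to the left, and move them right one step at a time. Fix the digits outside these intervals, so that $x=x_0+\sum_ib^{a_i}u_i$ with $u_i\in\mathcal S_\ell^s$ independent and uniform.

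The phase $\theta\cdot\mathbf F(x)+P(x)$ equals $b^a\theta\cdot\Gamma(u_1,\dots,u_d)$ plus terms which each omit some $u_i$. Applying Cauchy–Schwarz $d$ times removes those terms (see [12, Appendix A]), and gives
$$\Psi(\theta)^{2^d}\le\mathbb E\,e\big(b^a\theta\cdot\Gamma(v_1,\dots,v_d)\big).$$
Here the $v_i$ are independent, and each is the difference of two independent uniform elements of $\mathcal S_\ell^s$. Multiplying by the same bound for $-\theta'$, we obtain
$$\big(\Psi(\theta)\Psi(\theta')\big)^{2^d}\le\mathbb E\,e\big(b^a\theta\cdot\Gamma(v_1,\dots,v_d)-b^a\theta'\cdot\Gamma(v_1',\dots,v_d')\big).\tag{4.1}$$
This phase is multilinear in the pairs $(v_i,v_i')\in\mathbb Z^{2s}$.

Let $\gamma=|u-u'|$, where $u,u'$ are distinct random elements of $D$. Since $|D|\ge2$,
$$|\phi(t)|^2\le1-\mathbb E_\gamma\sin^2\pi\gamma t\le\exp(-\mathbb E_\gamma\sin^2\pi\gamma t).$$
Also $\sin^2(A+B)\le2\sin^2A+2\sin^2B$. So the Fourier transform of the law of $(v_i,v_i')$ at $(z,z')$ is at most
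$$\exp\Big(-\tfrac12\mathbb E_\gamma\sum_{l=1}^s\sum_{0\le j<\ell}\sin^2\pi\gamma b^j(z_l+z_l')\Big)\le\mathbb E_\gamma W_\ell\big(\gamma(z+z')\big).$$
The last step uses Jensen's inequality and the bound $e^{-t/2}\le1-0.36t$ on $[0,1]$.

The right side is the Fourier transform of the law of $(\gamma b^\ell h,\gamma b^\ell h)$, where $h\sim\nu_\ell$. By Lemma 4.1 we may give all $d$ pairs this law. Then (4.1) is at most
$$\mathbb E_{\gamma_1,\dots,\gamma_d}\Lambda_\ell\big(\gamma_1\cdots\gamma_db^{a+(d-1)\ell}(\theta-\theta')\cdot\Gamma\big),$$
and the result follows. ∎

## 5. The Weyl-type inequality

*Proof of Proposition 2.1.* The forms $F_i$ are linearly independent, so the vectors $\Gamma(e_{i_1},\dots,e_{i_d})\in\mathbb Z^R$ span $\mathbb R^R$. Fix one of them, and let $\alpha$ be its inner product with $\theta$. Put $\ell:=\lceil C\log(2/\delta)\rceil$ and $L:=b^\ell$, where $C=C(b,d)$ is large.

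We will show that $\alpha$ is within $L^{d^2}N^{-d}$ of a rational with denominator at most $L^{d^2}$. The proposition follows on applying this to $R$ independent vectors. We may assume $d\ell\le n$, since otherwise the claim is trivial. In the rest of this proof, implied constants depend only on $b$ and $d$.

Let $a\in[a_-,a_+]$ be an integer. Apply Proposition 4.2 with $\theta'=0$, noting that $\Psi(0)=1$. Delete all but one coordinate of each vector, and shorten the last $d-2$ of them. This gives
$$\delta^{2^d}\le\mathbb E\,e(gb^a\alpha x_1\cdots x_d)$$
for some $1\le g\le b^d$. Here the $x_i$ are independent integers of the form $\sum_{j\ge0}(\epsilon_j-\epsilon_j')b^j$, with model digits. The sum has $\ell$ terms for $i\le2$, and $\ell':=\lfloor\ell/10d\rfloor$ terms for $i\ge3$.

For $i\ge3$ we have $\mathbb P(x_i=0)=0.82^{\ell'}\le\delta^{2^d}/2d$. So we can fix nonzero $x_3,\dots,x_d$ for which
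$$\mathbb E\,e(\beta x_1x_2)\ge\delta^{2^d}/2,\qquad\text{where }\beta=hb^a\alpha,\quad h\in\mathbb Z,\quad 0<|h|\le b^dL^{1/10}.$$

Choose $t=t(b)$ so that a sum of $t$ independent copies of $\epsilon-\epsilon'$ lies in any given class modulo $b$ with probability at most $b^{-0.99}$. For $i=1,2$, let $X_i$ be a sum of $t$ independent copies of $x_i$. Then $|X_i|\le tL$, and revealing one digit at a time shows that $\mathbb P(X_i=x)\le L^{-0.99}$ for every $x$.

The Fourier transforms of $x_1$ and $x_2$ are nonnegative. Jensen's inequality, applied in each variable in turn, therefore gives
$$\mathbb E\,e(\beta X_1X_2)\ge(\delta^{2^d}/2)^{t^2}\ge L^{-0.01}.$$
By Dirichlet's theorem, there is a reduced fraction $p/q$ with $q\le L$ and $|\beta-p/q|\le1/qL$. As $x$ runs over any $\lceil q/2\rceil$ consecutive integers, the points $\beta x$ are $1/2q$-separated modulo $1$. By Cauchy–Schwarz and the large sieve,
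$$|\mathbb E\,e(\beta X_1X_2)|^2\ll L^{-1.98}(L/q+1)(L+q)\ll L^{0.02}/q.$$
Thus $q\ll L^{0.04}$. It follows that $b^a\alpha$ is within $1/L$ of a rational $r_a$ with denominator at most $L^{1/4}$.

This holds for every integer $a\in[a_-,a_+]$. As $|br_a-r_{a+1}|\le(b+1)/L<L^{-1/2}$, we must have $r_{a+1}=br_a$. Hence
$$|\alpha-b^{-a_-}r_{a_-}|=b^{-a_+}|b^{a_+}\alpha-r_{a_+}|\le L^{d^2}N^{-d}.$$
The denominator of $b^{-a_-}r_{a_-}$ is at most $L^{d^2}$, as required. ∎

## 6. Bilinear forms

In this section and the next, $k\le s$ is a fixed positive integer. We identify a real $s\times s$ matrix $A$ with the form $x\cdot Ay$.

**Definition 6.1.** A real multilinear form $T$ is *good* if there is $C$ such that $\Lambda_\ell(T')\le Ce^{-k\ell/10}$ for all $\ell$ and all $T'$ in some neighbourhood of $T$.

A *pair of height at most $H$* is a pair $(a,P)$ consisting of an integer $1\le a\le H$ and an integer matrix $P$ with $|P|\le H$. The matrix $A$ is *Liouville* if, for every $C$, there are arbitrarily large $H$ and pairs $(a,P)$ of height at most $H$ such that $aA-P$ is within $H^{-C}$ of a matrix of rank less than $k$.

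Good forms make up an open set, and a single constant $C$ serves on any compact subset of it. The aim of this section is the following result.

**Proposition 6.2.** *A matrix which is not Liouville is good.*

This is a kind of fractal uncertainty principle; the benefit of generic dilations in such principles is discussed in [10]. We prove it by estimating $L^q$ dimensions, following Shmerkin's approach to slicing problems [18].

For a bounded random vector $X$ and $q>1$, put
$$\dim_qX:=\liminf_{j\to\infty}\frac{-\log_2\sum_I\mathbb P(X\in I)^q}{(q-1)j},$$
where $I$ runs over dyadic cubes of side $2^{-j}$. We use two elementary facts. By convexity, adding an independent bounded vector to $X$ cannot decrease $\dim_qX$. Also, if $\dim_qX\ge\kappa$ for all $q>1$, then $\mathbb P(|X-x|\le\rho)\ll_\varepsilon\rho^{\kappa-\varepsilon}$ uniformly in $x$ and $\rho\le1$.

The following is the main theorem of Corso and Shmerkin [7, Theorem 1.9], in the case where the driving system is a single point.

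**Theorem 6.3.** *Let $M\ge2$ be an integer and let $X=\sum_{i\ge1}M^{-i}Y_i$, where the $Y_i$ are independent and identically distributed on a finite subset of a nonzero Euclidean space, with point masses $p_1,p_2,\dots$. Suppose there is $c>0$ such that, for infinitely many $t$, distinct values of $(Y_1,\dots,Y_t)$ give sums $\sum_{i\le t}M^{-i}Y_i$ at distance at least $c^t$. Let $q>1$. Then either*
$$\dim_qX=\frac{-\log\sum_jp_j^q}{(q-1)\log M},$$
*or $\dim_qX\ge1+\dim_q\pi X$ for some orthogonal projection $\pi$ onto a hyperplane.*

In the first case, $\dim_qX\ge-\log(\max_jp_j)/\log M$. We cannot exclude the second case, and separation may fail after projecting. The next lemma shows that the dimension gained on projecting pays for these failures.

**Lemma 6.4.** *Suppose that $A$ is not Liouville. Let $\alpha,\beta\ge0$ satisfy $\alpha+\beta\le1$. Let $X_1,\dots,X_{2s}\in[0,1]$ be independent, each with independent and identically distributed base $M$ digits. Suppose that each value of a digit of $X_i$ has probability at most $M^{-\alpha}$ if $i\le s$, and at most $M^{-\beta}$ if $i>s$. Then*
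$$X:=A(X_1,\dots,X_s)-(X_{s+1},\dots,X_{2s})$$
*satisfies $\dim_qX\ge\alpha k+\beta s$ for every $q>1$.*

*Proof.* Fix $q$. Write $X=\sum X_if_i$, where $f_i=Ae_i$ and $f_{s+i}=-e_i$ for $i\le s$. For a subspace $V\subseteq\mathbb R^s$ and a set $J\subseteq\{1,\dots,2s\}$, let $X_{V,J}$ be the projection of $\sum_{i\in J}X_if_i$ to $V^\perp$. We modify $V$, $J$ and an infinite set $\mathcal T\subseteq\mathbb N$, maintaining the inequality
$$\dim_qX\ge\dim V+\dim_qX_{V,J}.\tag{6.1}$$
Begin with $V=0$, $J=\{1,\dots,2s\}$ and $\mathcal T=\mathbb N$. Stop if $J$ is empty. Otherwise, set
$$\Delta_t:=\min\Big\{\operatorname{dist}\Big(\sum_{i\in J}c_if_i,\,V\Big):c\in\mathbb Z^J,\ 0<|c|<M^t\Big\}.$$

Suppose first that $\Delta_t^{1/t}\to0$. Choose a minimising vector $c$ for each $t\in\mathcal T$. Pass to an infinite subset of $\mathcal T$ on which the first nonzero entry of $c$ has a fixed index, and remove that index from $J$. This preserves (6.1).

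If $\Delta_t^{1/t}\not\to0$, then $V\ne\mathbb R^s$ and Theorem 6.3 applies to $X_{V,J}$. In its first case, stop. In its second case, add the kernel of $\pi$ to $V$, which also preserves (6.1).

The process ends after at most $3s$ modifications. Let $v$ be the final dimension of $V$. Suppose that $r_1$ indices at most $s$, and $r_2$ indices greater than $s$, have been removed. Then
$$\dim_qX\ge v+\alpha(s-r_1)+\beta(s-r_2).\tag{6.2}$$

For each removed index $i$ and each $t\in\mathcal T$, we have an integer vector $(g_i,g_i')\in\mathbb Z^s\times\mathbb Z^s$ of norm less than $M^t$ whose first nonzero entry has index $i$. Since $V$ only grew,
$$\operatorname{dist}(Ag_i-g_i',V)\le\varepsilon_t,\qquad\text{where }\varepsilon_t^{1/t}\to0.$$

For removed $i>s$ we have $g_i=0$, and the corresponding $g_i'$ are linearly independent. They form an integer matrix with a nonzero minor of order $r_2$. If $r_2>v$, that minor would be $O(\varepsilon_tM^{st})=o(1)$. Hence $r_2\le v$.

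For each $i\le s$ that was not removed, put $g_i=e_i$ and $g_i'=0$. Let $U,U'$ be the matrices with columns $g_i,g_i'$ for $i\le s$. Then $U$ is triangular and invertible, and $AU-U'$ is within $\varepsilon_t$ of a matrix of rank at most $v+s-r_1$. Multiplying by the adjugate, we find that $(\det U)A-U'\operatorname{adj}U$ is within $\varepsilon_te^{O(t)}$ of such a matrix. The integers involved have size $e^{O(t)}$. As $A$ is not Liouville, $v+s-r_1\ge k$.

So the right side of (6.2) is at least $v+\alpha(k-v)+\beta(s-v)\ge\alpha k+\beta s$. ∎

*Proof of Proposition 6.2.* Put
$$J_\ell(A):=\sup_{z\in\mathbb R^s}\mathbb E_{y\sim\mu_\ell}W_\ell(Ay+z).$$
Then $\Lambda_\ell(A)=\mathbb E\,W_\ell(A(y-y'))\le J_\ell(A)\le1$. Since $|w'/w|\le2$, for real numbers $z,z'$ we have
$$W_\ell(z')\le\exp(2b^\ell|z-z'|)\,W_\ell(z).\tag{6.3}$$

Write a sample of $\mu_{\ell+\ell'}$ as $y=y_1+b^{-\ell}y_2$, with $y_1\sim\mu_\ell$ and $y_2\sim\mu_{\ell'}$. By (6.3),
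$$W_{\ell+\ell'}(Ay+z)\le C\,W_\ell(Ay_1+z)\,W_{\ell'}\big(Ay_2+b^\ell(Ay_1+z)\big),$$
where $C$ is locally uniform in $A$. Thus $J_{\ell+\ell'}\le CJ_\ell J_{\ell'}$, a submultiplicativity property like that of Dyatlov and Jin [11]. Each $J_\ell$ is continuous in $A$. It therefore suffices to find one $\ell\ge1$ with $CJ_\ell(A)<e^{-k\ell/10}$.

Let $m:=1000s$ and $M:=b^m$. Define $\alpha,\beta$ by $b^\alpha=10/9$ and $b^\beta=0.82b$, so that $\alpha+\beta<1$. By orthogonality,
$$\sum_{0\le a<M}W_m(a/M)=0.82^mM=M^\beta.$$
In Lemma 6.4, let $(X_1,\dots,X_s)$ be the infinite sum $\sum_{i\ge1}b^{-i}\epsilon_i$. For $i>s$, let each base $M$ digit of $X_i$ equal $a$ with probability $M^{-\beta}W_m(a/M)$. The hypotheses of the lemma hold.

Take $\ell=mt$. If $z\in[0,1)$ has base $M$ digits $a_1,a_2,\dots$, then (6.3) gives
$$W_\ell(z)\le\prod_{i\le t}e^2W_m(a_i/M)\le e^{2t}b^{\beta\ell}\,\mathbb P\big(|X_{s+1}-z|\le b^{-\ell}\big).$$
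Apply this to the fractional part of each coordinate of $Ay+z$. We may couple $y$ to lie within $b^{-\ell}$ of $(X_1,\dots,X_s)$. Only boundedly many integer translates arise, because $X$ is bounded. Hence
$$J_\ell(A)\ll e^{2st}b^{\beta s\ell}\sup_x\mathbb P\big(|X-x|\le C'b^{-\ell}\big)\ll_\varepsilon e^{\ell/500}\,b^{\varepsilon\ell}\,0.9^{k\ell}.$$
Since $\log(10/9)>0.105$, this is $o(e^{-k\ell/10})$ if $\varepsilon$ is small. ∎

## 7. From bilinear to multilinear

Here we prove the decay estimate that will be combined with Proposition 4.2.

**Proposition 7.1.** *If $\operatorname{rk}\mathbf F\ge dk$, then the set of $\xi\in\mathbb R^R$ for which $\xi\cdot\Gamma$ is not good has Hausdorff dimension zero.*

For a multilinear form $T$, write $T_h:=T(h,\cdot,\dots,\cdot)$. The inductive step is the following lemma.

**Lemma 7.2.** *Let $T$ be $r$-linear with $r\ge3$. Let $Z\subset\mathbb R^s$ be a real algebraic set of dimension at most $s-k$, and let $Y_m\subset\mathbb R^s$ be sets of cardinality $O(e^{m/200})$. Suppose that whenever $h\in[-1,1]^s$ and $T_h$ is not good, we have $\operatorname{dist}(h,Y_m+Z)<b^{-m}$ for infinitely many $m$. Then $T$ is good.*

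*Proof.* Let $u,u'\sim\mu_m$ be independent, and let $\Omega_m$ be the event that $\operatorname{dist}(u-u',Y_m+Z)\le2b^{-m}$. A coordinate of $u$ lies in a given interval of length $4b^{-m}$ with probability $O(0.9^m)$. By Lemma A.1, $\mathbb P(\Omega_m)\ll e^{m/200}0.9^{km}$. We may therefore choose $m_0\ge1$ with
$$\sum_{m\ge m_0}\mathbb P(\Omega_m)e^{km/10}\le\tfrac12.\tag{7.1}$$

The set of $h\in[-1,1]^s$ for which $T_h$ is not good is compact. So for some $m_1$ it is covered by the open sets $U_m:=\{h:\operatorname{dist}(h,Y_m+Z)<b^{-m}\}$ with $m_0\le m\le m_1$. The rest of the cube is also compact. Hence there is $C$ such that $\Lambda_\ell(T'_h)\le Ce^{-k\ell/10}$ for all $h$ in the rest of the cube and all $T'$ near $T$.

Fix such a $T'$ and let $\ell\ge m_1$. Define $f_y\in L^2(\nu_\ell^{r-1})$ by $f_y(h_2,\dots,h_r):=e(b^\ell T'(y,h_2,\dots,h_r))$. Then
$$\Lambda_\ell(T')=\mathbb E_{y,y'\sim\mu_\ell}\langle f_y,f_{y'}\rangle,\qquad\langle f_y,f_{y'}\rangle=\Lambda_\ell(T'_{y-y'}).$$
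Classify $(y,y')$ by the least $m\in[m_0,m_1]$ for which their $m$-digit truncations $u,u'$ satisfy $\Omega_m$. If there is no such $m$, then $y-y'$ lies in none of these $U_m$. Such pairs contribute at most $Ce^{-k\ell/10}$.

Membership of class $m$ depends only on $u$ and $u'$. Given these, the mean of $\langle f_y,f_{y'}\rangle$ is $\langle g_u,g_{u'}\rangle$, where $g_u:=\mathbb E(f_y\mid u)$. Now
$$\langle g_u,g_u\rangle=\mathbb E\,e\big(b^{\ell-m}T'(h,h_2,\dots,h_r)\big),$$
where $h\sim\nu_{\ell-m}$ and $h_i\sim\nu_\ell$. By Lemma 4.1 this is at most $\Lambda_{\ell-m}(T')$. Cauchy–Schwarz therefore gives
$$\Lambda_\ell(T')\le Ce^{-k\ell/10}+\sum_{m=m_0}^{m_1}\mathbb P(\Omega_m)\Lambda_{\ell-m}(T').$$
By (7.1) and induction on $\ell$, we conclude that $\Lambda_\ell(T')\le\max(2C,e^{km_1/10})e^{-k\ell/10}$. ∎

For an $r$-linear form $T$, let $\operatorname{gr}T$ be the codimension in $(\mathbb C^s)^{r-1}$ of the set on which $T(h_1,\dots,h_{r-1},\cdot)=0$. This is the geometric rank, in the terminology of [15]. For $r=2$ it is the usual rank.

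**Lemma 7.3.** *If $T$ is a real $r$-linear form with $r\ge3$ and $\operatorname{gr}T\ge rk$, then $T$ is good.*

*Proof.* Counting dimensions of fibres shows that the constructible set $\{h\in\mathbb C^s:\operatorname{gr}T_h<(r-1)k\}$ has dimension less than $s-k$. Let $Z$ be the set of real points of its Zariski closure. If $r\ge4$, then by induction $T_h$ is good for $h\notin Z$, and Lemma 7.2 applies with $Y_m=\{0\}$.

It remains to treat $r=3$, when $Z=\{h:\operatorname{rank}T_h<2k\}$. Put $H_m:=\exp(m/200(s^2+1))$, and let $C_0$ be large. Call a pair $(a,P)$ of height at most $H_m$ an *$m$-witness* for $h\in[-1,1]^s$ if $aT_h-P$ is within $b^{-C_0m}$ of a matrix of rank less than $k$. By Proposition 6.2, if $T_h$ is not good then $h$ has an $m$-witness for infinitely many $m$.

Suppose that $h$ and $h'$ share an $m$-witness. Then $T_{h-h'}$ is within $2b^{-C_0m}$ of a matrix of rank less than $2k$, so its minors of order $2k$ are $O(b^{-C_0m})$. Łojasiewicz's inequality [5] states that, on a compact set, the distance to the real zero set of a polynomial $f$ is $O(|f|^c)$ for some $c>0$. Apply this to the sum of the squares of the minors. If $C_0$ is large enough, it gives $\operatorname{dist}(h-h',Z)<b^{-m}$.

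There are $O(e^{m/200})$ pairs of height at most $H_m$. For each pair that is an $m$-witness for some $h$, put one such $h$ in $Y_m$. Lemma 7.2 now applies. ∎

*Proof of Proposition 7.1.* Let $\xi\ne0$. As in [4], intersect the cone $\{(\xi\cdot\Gamma)(h_1,\dots,h_{d-1},\cdot)=0\}$ with the diagonal, which has codimension $(d-2)s$. The result is the singular locus of $\xi\cdot\mathbf F$. Therefore $\operatorname{gr}(\xi\cdot\Gamma)\ge\operatorname{rk}\mathbf F\ge dk$. For $d\ge3$, Lemma 7.3 shows that every $\xi\ne0$ gives a good form.

Now let $d=2$. By compactness, $\xi\cdot\Gamma$ is at distance $\gg|\xi|$ from the matrices of rank less than $2k$. So for a given pair $(a,P)$, the set of $\xi$ for which $a\,\xi\cdot\Gamma-P$ is within $\rho$ of a matrix of rank less than $k$ has diameter $O(\rho)$.

Fix $C$ and group the heights dyadically. We obtain, for each $j$, a family of $O(2^{j(s^2+1)})$ balls of radius $O(2^{-Cj})$. Every $\xi$ with $\xi\cdot\Gamma$ Liouville is covered by infinitely many of these families. Such $\xi$ therefore form a set of dimension at most $(s^2+1)/C$. Let $C\to\infty$ and apply Proposition 6.2. ∎

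## 8. The measure of the large values

*Proof of Proposition 2.2.* Take $k:=\lfloor\operatorname{rk}\mathbf F/d\rfloor$. Since $Rd^22^d\log b>17$, we have
$$k\ge20.9\,Rd^22^d\log b.\tag{8.1}$$
Fix a small $\varepsilon>0$. Consider the set of $\xi\in[-1,1]^R$ for which $g\xi\cdot\Gamma$ fails to be good for some integer $1\le g\le b^d$. It is compact, and has dimension zero by Proposition 7.1. Cover it by finitely many open cubes $O_i$, of sides $b^{-m_i}$ with $m_i$ positive integers, such that $\sum_ib^{-\varepsilon m_i}\le1$. On the rest of $[-1,1]^R$, compactness gives a uniform bound $\Lambda_\ell(g\xi\cdot\Gamma)\le Ce^{-k\ell/10}$ for all these $g$.

Let $E:=\{\theta\in\mathbb R^R:\Psi(\theta)\ge\delta\}$. Let $\ell$ be the least positive integer with $Ce^{-k\ell/10}<\delta^{2^{d+1}}$. By (8.1),
$$b^{Rd^2\ell}\ll\delta^{-20/20.9}.\tag{8.2}$$
If $d\ell>n$, the proposition follows from (8.2) alone. Otherwise put $j_\pm:=a_\pm+(d-1)\ell$, so that $j_+\le dn$ and $j_+-j_-=dn-d^2\ell$.

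Let $j\in[j_-,j_+]$ be an integer. If $\theta,\theta'\in E$ and $|\theta-\theta'|\le b^{-j}$, then Proposition 4.2 forces $b^j(\theta-\theta')\in\bigcup_iO_i$. Fixing $\theta'$, we see that the part of $E$ in a cube of side $b^{-j}$ is covered by cubes of sides $b^{-j-m_i}$, one for each $i$.

This replacement does not increase the sum of the $\varepsilon$th powers of the sides. Repeat it until all sides are at most $b^{-j'}$; they are then all $\gg b^{-j'}$. We obtain the following statement.

> $(*)$ If $j_-\le j\le j'\le j_+$ are integers, the part of $E$ in a cube of side $b^{-j}$ is covered by $O(b^{\varepsilon(j'-j)})$ cubes of side $b^{-j'}$.

Using $(*)$ over the whole range would lose a small power of $N$. Proposition 2.1 lets us skip the middle of the range. Let $Q\ll\delta^{-K}$ be as in that proposition, and let $m$ be the least integer with $b^m\ge8Q^2$. We claim that the part of $E$ in a cube of side $b^{-j_-}$ is covered by $O(b^{2\varepsilon m})$ cubes of side $b^{-j_+}$.

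If $j_+-j_-\le2m$, this is $(*)$. Otherwise $N^d\ge b^{2m}$, and we first apply $(*)$ with $j'=j_-+m$. The resulting cubes have side at most $1/8Q^2$. Each point of $E$ lies within $QN^{-d}\le1/8Q^2$ of a rational point with denominator at most $Q$, and these rational points are $Q^{-2}$-separated. So all the points of $E$ in one cube are close to the same rational point, and lie in a cube of side $2QN^{-d}\le b^{-(j_+-m)}$. A second application of $(*)$ proves the claim.

It follows that
$$\operatorname{meas}(E\cap[0,1]^R)\ll b^{2\varepsilon m}b^{-R(j_+-j_-)}\ll\delta^{-4K\varepsilon}\,b^{Rd^2\ell}N^{-dR}.$$
Since $20/20.9<0.96$, the result follows from (8.2) once $\varepsilon$ is small enough. ∎

This completes the proof of Theorem 1.1.

## 9. Local conditions

We now prove Theorem 1.2, so $R=1$ and $\mathbf m=0$. By Theorem 1.1, we must decide when all the local densities are positive. For $p\nmid b$, Hensel's lemma gives $\sigma_p(0)>0$ if there is a nontrivial zero. If there is none, then $|F(x)|_p\gg|x|_p^d$, and $\sigma_p(0)=0$ because $s>d$.

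At the other two places we use (3.3). It shows that $\sigma_\infty$ is Hölder continuous with exponent $\eta/2$. Together with (3.4), it also shows that
$$b^j\lambda_b\{F\equiv0\ (\mathrm{mod}\ b^j)\}=\sigma_b(0)+O(2^{-\eta j}).$$
Since $\eta$ depends only on $b$ and $d$, there is $\gamma=\gamma(b,d)\in(0,1)$ such that
$$\begin{aligned}\sigma_\infty(0)=0&\ \Longrightarrow\ \lambda_\infty\{|F|\le b^{-j}\}=o((\gamma/b)^j),\\ \sigma_b(0)=0&\ \Longrightarrow\ \lambda_b\{F\equiv0\ (\mathrm{mod}\ b^j)\}=o((\gamma/b)^j).\end{aligned}\tag{9.1}$$

Given integers $j_1,\dots,j_s$, a *cell of level $j$* is obtained by prescribing the first $j+j_i$ digits of the $i$th coordinate, for each $i$. These are the leading digits in the real case and the lowest digits in the $b$-adic case.

*The $b$-adic density.* Let $x$ satisfy condition (2). Write $e_p:=v_p(b)$ for each of the $\omega$ primes $p\mid b$. By pigeonhole, there is a set $I$ of at least $s/2b$ indices on which $v_p(\partial_iF(x))=r_p+e_pw_{i,p}$, with integers $w_{i,p}$ and with $r_p$ independent of $i$. Choose integers $t_p$ minimising
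$$\sum_{i\in I}\Big(\max_p(t_p-w_{i,p})-\frac1\omega\sum_pt_p\Big).$$
The minimum exists because this expression is bounded below and lies in $\frac1\omega\mathbb Z$. Adding a constant to all the $t_p$, we may assume that $\Delta:=\prod_pp^{r_p+e_pt_p}$ is an integer. Increasing one $t_p$ by $1$ cannot lower the expression, so each $p$ attains the maximum for at least $|I|/\omega$ indices $i$.

Put $j_i:=\max_p(t_p-w_{i,p})$ for $i\in I$, and take $j_i$ large for $i\notin I$. Then every $c_i:=b^{j_i}\partial_iF(x)/\Delta$ lies in $\mathbb Z_b$. For each $p\mid b$, at least $|I|/\omega$ of them are units at $p$. Thus for each $a\not\equiv0\pmod b$, at least this many factors of $\prod_i\phi(ac_i/b)$ have modulus bounded away from $1$ in terms of $b$. If $s_0$ is large, it follows that for uniform $u\in D^s$ the sum $\sum c_iu_i$ takes each value modulo $b$ with probability at least $\gamma/b$.

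Work inside a cell of large level $j_0$ containing $x$. For $y$ in this cell, $j\ge j_0$ and $z\in\mathbb Z_b^s$, Taylor's formula gives
$$F\big(y+(b^{j+j_i}z_i)_i\big)\equiv F(y)+\Delta b^j\sum_ic_iz_i\pmod{\Delta b^{j+1}}.$$
In particular, $\Delta b^{j_0}$ divides $F$ throughout the initial cell. Moreover, if $\Delta b^j$ divides $F$ on a cell of level $j$, then $\Delta b^{j+1}$ divides $F$ on a proportion at least $\gamma/b$ of its subcells of level $j+1$. By (9.1), $\sigma_b(0)>0$.

*The real density.* Let $x$ satisfy condition (1). Choose $j_i$ so that $c_i:=b^{-j_i}\partial_iF(x)$ is either zero or has modulus in $[1,b)$. For $u\in D^s$ put $Y(u):=\sum c_i(u_i-\bar u)$, where $\bar u$ is the mean of $D$. Let $Y_-<0<Y_+$ be its extreme values and $V$ its standard deviation. Then $V^2\ge s/8$. Changing one digit at a time shows that consecutive values of $Y$ differ by at most $b^2$.

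Define the *offset* of a cell of level $j$ to be $\rho:=-b^jF(\bar y)$, where $\bar y$ is its barycentre. Again work inside a cell of large level $j_0$ containing $x$. Appending a digit vector $u$ changes the offset to
$$\rho'=b\rho-Y(u)+o(1),\tag{9.2}$$
where the error tends to zero uniformly as $j_0\to\infty$. Call a cell *central* if $|\rho|\le V$.

We first find a central cell. The initial cell has offset $\sum_{l\ge1}b^{-l}Y(u^{(l)})+o(1)$, where the $u^{(l)}$ are the remaining digits of $x$. Some $x_i$ with $c_i\ne0$ is irrational, so we can choose $j_0$ arbitrarily large with its next two digits different. The offset then lies between $Y_-/(b-1)$ and $Y_+/(b-1)$, at distance at least $b^{-2}-o(1)$ from both.

If $b\rho\in[Y_--b^2,Y_++b^2]$, then some subcell has offset of modulus at most $b^2+1\le V$. If $b\rho>Y_++b^2$, append a digit vector with $Y(u)=Y_+$. By (9.2), the offset stays positive and its distance below $Y_+/(b-1)$ at least doubles. So finitely many such steps lead to the first case. The case $b\rho<Y_--b^2$ is symmetric.

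Now append $m$ random digit vectors to a central cell. For fixed $m$ and large $j_0$, the new cell is central provided that $\sum_{l\le m}b^{-l}Y(u^{(l)})$ is within $Vb^{-m}/2$ of $\rho$. This sum has standard deviation between $V/b$ and $V$. By the Berry–Esseen theorem, the event has probability at least
$$c(b)\,b^{-m}-C(b)\,s^{-1/2},$$
where the positive constants depend only on $b$. Choose $m$ with $\gamma^m\le c(b)/2$, and then $s_0$ so that this probability is at least $(\gamma/b)^m$. On a central cell of level $j$ we have $|F|\ll b^{-j}$. Iterating and using (9.1), we get $\sigma_\infty(0)>0$.

*Necessity.* Suppose that there are $\gg|D|^{ns}N^{-d}$ zeros. Prescribe the top $j$, or the bottom $j$, digits of every variable. As a polynomial in the remaining parts, $F$ has leading form $F$ or $b^{dj}F$. By (2.1) with $n-j$ in place of $n$, and the periodicity of $\Psi$, the proportion of zeros with these digits is $O(b^{dj}|D|^{-js})$.

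Read the digits of a random zero from either end, and take a weak limit as $n\to\infty$. For $v=\infty$ and $v=b$ this gives a probability measure $\tau_v$ on digit sequences representing local zeros. It gives each cylinder of length $j$ at most $O(b^{dj})$ times its uniform measure.

Since $F$ is nonsingular, any $r$ of its partial derivatives cut out an algebraic set of codimension $r$. So the points violating the requirements in (1) or (2) lie in countably many algebraic sets of codimension at least $r:=\lceil s/2b\rceil$, over $\mathbb R$ or over some $\mathbb Q_p$ with $p\mid b$. By stratification and the implicit function theorem, these are covered by countably many graphs on which $r$ coordinates are Lipschitz functions of the others.

Consider the cylinders of length $j$ that meet one graph. Given the digits of the other coordinates, each of the $r$ dependent coordinates is confined to a ball of radius $O(b^{-j})$ or $O(|b|_p^j)$, respectively. Since $D$ is not contained in one class modulo $p$, each of these conditions has probability $O((1-1/b)^j)$. The graph therefore has $\tau_v$-measure $O(b^{dj}(1-1/b)^{rj})$ for all $j$. This tends to zero if $s_0>2db^2\log b$. Hence $\tau_v$-almost every zero satisfies (1) or (2), as appropriate. This completes the proof of Theorem 1.2. ∎

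## Appendix A. Random boxes and algebraic sets

The following estimate was used in Lemma 7.2. The proof is a weighted form of a standard argument for counting the grid cubes that meet a variety.

**Lemma A.1.** *Let $1\le k\le s$. Let $Z\subset\mathbb R^s$ be the zero set of a real polynomial of degree at most $\Delta$, with $\dim Z\le s-k$. Let $I_1,\dots,I_s$ be independent random compact intervals, each taking finitely many values, with $\mathbb P(x\in I_i)\le p\le1$ for all $x$ and $i$. Then $I_1\times\dots\times I_s$ meets $Z$ with probability at most $C(s,\Delta)p^k$.*

*Proof.* We induct on $s$. For all but finitely many $c$, the slice $Z\cap\{x_i=c\}$ has dimension at most $s-k-1$, and so is empty if $s=k$. Enlarge the intervals slightly so that their endpoints avoid the exceptional values. A small enough enlargement creates no new intersections among them, so the hypothesis is preserved.

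The number of connected components of $Z$ is bounded in terms of $s$ and $\Delta$ (see [5]). Choose a point in each. A box meeting $Z$ either contains one of these points or meets $Z$ in one of its $2s$ faces. The first event has probability $O_{s,\Delta}(p^s)$. The second is impossible if $s=k$. If $s>k$, condition on the interval that determines the face, and apply the inductive hypothesis to the corresponding slice. ∎
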